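\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\LS}{\mathsf{LS}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\bits}{\{0,1\}}

\begin{document}
\title{Random CNFs are Hard for Cutting Planes and Lov\'asz--Schrijver up to the Spectral Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random $k$-CNFs of logarithmic width are known to be hard for Cutting Planes near the satisfiability threshold.
We extend this to much denser formulas and to much stronger inference rules.
For every $\varepsilon>0$ and $k\ge c_\varepsilon\log n$, a random $k$-CNF with $n$ variables and $m$ clauses requires refutations of length $2^{\Omega(n/m^{(2+\varepsilon)/k})}$ with high probability.
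This is $2^{\Omega(n)}$ for $m=2^{O(k)}$, and it remains exponential for $m\le n^{\alpha k}$ with any constant $\alpha<1/2$.
The bound holds for every sound system of linear inequalities whose inferences have at most $2^{\gamma k}$ premises, for a constant $\gamma>0$.
In particular, it holds for dag-like Lov\'asz--Schrijver proofs with squares and rounding.
For $m=2^{O(k)}$ every constant $\gamma<1$ is allowed once $k/\log n$ is large enough, and this is optimal.
\end{abstract}

\section{Introduction}

Random formulas are a basic source of hard instances of satisfiability.
In the model $\cF(m,n,k)$ one draws $m$ independent uniform clauses, each on $k$ distinct variables out of $n$.
For $m\ge n2^k$ the resulting formula is unsatisfiable with high probability, and one asks how hard this is to certify.
Feige \cite{Feige} showed that hardness of this task has strong consequences for approximation algorithms.
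A lower bound in a proof system establishes such hardness for all algorithms whose runs can be recorded as proofs in that system.

The difficulty depends on the number of clauses.
For fixed $k$, spectral algorithms refute in polynomial time from about $n^{k/2}$ clauses onwards \cite{AOW}, and this is called the \emph{spectral threshold}.
Below it, Raghavendra, Rao and Schramm \cite{RRS} obtain time $\exp(\tilde O(n^\delta))$ when $m/n\ge\tilde O(n^{(k/2-1)(1-\delta)})$.
For large $k$ and $m=n^{\alpha k}$, their exponent $\delta$ is about $1-2\alpha$.
Lower bounds for such dense formulas are known for Resolution \cite{BKPS,BW} and Sum-of-Squares \cite{KMOW}.

For Cutting Planes, exponential lower bounds on random formulas were proved by Fleming, Pankratov, Pitassi and Robere \cite{FPPR}, and independently by Hrube\v{s} and Pudl\'ak \cite{HP}, for $k=\Theta(\log n)$.
Sokolov \cite{Sokolov} improved the bound to $2^{\Omega(n)}$.
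These results have two limitations.
First, they apply only to $m=2^{O(k)}$ clauses.
Their proofs divide the variables between two players, and for $m\ge 2n8^k$ one of the players always holds an unsatisfiable subformula (Proposition~\ref{prop:limits}).
Second, they treat inferences with two premises.
This leaves out the Lov\'asz--Schrijver systems $\LS$ and $\LS_+$ \cite{LS,GHP}, where a single step may use on the order of $n^2$ earlier inequalities.

Our main result, Theorem~\ref{thm:main}, removes both limitations.
We allow any linear inequality to be inferred from any $f$ earlier ones that imply it over $\bits^n$, and we call $f$ the \emph{fan-in}.
For constants $0<\gamma<1$ and $\varepsilon>0$, and for $k$ at least a suitable constant times $\log n$, we show that with high probability every refutation of fan-in $2^{\gamma k}$ has length
\[
 2^{\Omega(n/m^{\sigma/k})},\qquad\text{where }\sigma=\frac{2}{1-\gamma}+\varepsilon .
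\]
There is no restriction on the coefficients or on the shape of the proof.
The theorem has three consequences.
\begin{enumerate}
\item With $m=n^{\alpha k}$ clauses and $\alpha<1/2$, Cutting Planes requires length $2^{\Omega(n^{1-2\alpha-\varepsilon})}$.
For $k=\Theta(\log n)$ this takes the hard range from polynomially many clauses to $n^{\Theta(\log n)}$ clauses.
The exponent is the large-$k$ limit of the spectral trade-off above.
\item The same bound holds for dag-like $\LS_+$ combined with Cutting Planes.
For $m=2^{O(k)}$ it is $2^{\Omega(n)}$, which is optimal up to the constant in the exponent.
We know of no earlier superpolynomial lower bound for dag-like $\LS$ on random CNFs.
\item For $m=2^{O(k)}$, fan-in $2^{(1-\varepsilon)k}$ still requires length $2^{\Omega(n)}$.
In contrast, fan-in $n2^k\le2^{(1+\varepsilon)k}$ allows a refutation with a single inference.
\end{enumerate}

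The proof divides the variables into many blocks, so that no clause is concentrated in one of them.
We walk backwards through the refutation, holding a product set of assignments that all violate the current line.
This set is close to uniform apart from a few fixed variables.
To move to a premise, we draw a random point from the set and replace the factors one block at a time.
A replacement may fix new variables and so endanger some clauses.
When a clause first becomes endangered, however, it still has $\Omega(k)$ free variables in the other blocks, and these satisfy it except with probability $2^{-\Omega(k)}$.
This probability is small enough for a union bound over the premises.
We therefore never have to combine the fixed variables of different premises, which is why the fan-in can be far larger than $n$.

The theorem does not settle everything.
The argument needs logarithmic width and says nothing about constant $k$.
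Also, the upper bound we have for Cutting Planes is $2^{O(k+n/m^{1/k})}$.
For dense formulas this leaves a gap between $m^{1/k}$ and $m^{2/k}$, and we obtain nothing above the spectral threshold.

\subsection{Related Work}

The lower bounds of \cite{FPPR,HP} go through monotone real circuits.
They generalize the interpolation method of Pudl\'ak \cite{Pudlak}, which Filmus, Hrube\v{s} and Lauria \cite{FHL} had extended to semantic inferences.
Sokolov \cite{Sokolov} argues directly, by bottleneck counting in the style of Haken and Cook \cite{HC}.
The case of our theorem with fan-in two and $m$ near the satisfiability threshold is his result.

For Lov\'asz--Schrijver systems, there are rank lower bounds on random formulas \cite{BGHMP} and size lower bounds for tree-like proofs \cite{PS}.
Dash \cite{Dash} proved an exponential bound for a restricted lift-and-project system.
A recent preprint of Sheshadri \cite{Sheshadri} gives exponential bounds for dag-like $\LS_+$ together with Cutting Planes.
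Its hard instances are lifted parity formulas, and we do not use its results.

Several of our tools come from lifting theorems.
Spread sets and Fact~\ref{fact:spread} are from \cite{GLMWZ,GPW}, and they were applied to the communication complexity of random CNFs in \cite{RSSY}.
Deleting a small error set for each line, and then walking through the proof with a structured product set, is the method of Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS}.
Lemma~\ref{lem:clean} is a simple relative of their triangle lemma.
G\"o\"os, Koroth, Mertz and Pitassi \cite{GKMP} extended that method to many parties.
The new part of our argument is Lemma~\ref{lem:transfer}, which treats all blocks and all premises using one random point.

\section{Definitions and Preliminaries}

Logarithms are to base $2$, and we identify variables with their indices in $[n]$.
In a $k$-CNF every clause has exactly $k$ distinct variables, and clauses are counted with multiplicity.
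A clause with positive variables $C^+$ and negated variables $C^-$ is represented by the inequality
$\sum_{i\in C^+}x_i+\sum_{i\in C^-}(1-x_i)\ge1$.

\begin{defn}
A \emph{semantic refutation of fan-in $f$} of a CNF $F$ is a sequence $L_1,\dots,L_\ell$ of linear inequalities with real coefficients, called \emph{lines}, such that no point of $\bits^n$ satisfies $L_\ell$, and each line $L_j$ either
\begin{itemize}
\item represents a clause of $F$, or
\item has a set of at most $f$ earlier lines, its \emph{premises}, such that every point of $\bits^n$ satisfying the premises satisfies $L_j$.
\end{itemize}
The \emph{length} of the refutation is $\ell$.
\end{defn}

A \emph{Cutting Planes step} introduces an axiom $x_i\ge0$ or $1-x_i\ge0$, adds two lines, or divides a line by a positive integer that divides its variable coefficients and rounds up the constant.
Each of these is sound and has at most two premises.

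\begin{defn}
Let $g_1\ge0,\dots,g_s\ge0$ be earlier lines, with each $g_i$ affine.
A \emph{degree-$D$ step} derives a linear inequality $g\ge0$ from an identity on $\bits^n$ of the form
\[
 g=\sum_u h_u\prod_{i\in S_u}g_i .
\]
Here the sum is finite, each $S_u$ is a possibly empty multiset of indices, each $h_u$ is a polynomial that is nonnegative on $\bits^n$, and $\deg h_u+|S_u|\le D$.
\end{defn}

An $\LS$ step is a degree-$2$ step in which each $h_u$ is a nonnegative multiple of $1$, $x_i$ or $1-x_i$, and $|S_u|\le 1$.
An $\LS_+$ step also allows squares of affine functions as terms.
These systems are sometimes presented with quadratic inequalities as intermediate lines.
Only linear lines may be multiplied, so each quadratic line is a sum of terms as above.
Hence the linear lines alone form a refutation by degree-$2$ steps.

\begin{prop}\label{prop:fanin}
For $D\ge1$, a refutation by Cutting Planes steps and degree-$D$ steps is a semantic refutation of fan-in $D(n+1)^D$.
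\end{prop}
\begin{proof}
Functions of degree at most $D$ on $\bits^n$ form a vector space of dimension at most $(n+1)^D$.
By Carath\'eodory's theorem for cones, $g$ is a nonnegative combination of at most $(n+1)^D$ of the terms in its identity.
These terms involve at most $D(n+1)^D$ earlier lines.
At a Boolean point satisfying those lines, every chosen term is nonnegative, and so is $g$.
\end{proof}

\subsection{Spread Sets and Boxes}

Fix $0<\eta<1$.
For a nonempty set $Y\subseteq\bits^V$, let $\fix(Y)$ be the set of coordinates on which all members of $Y$ agree.

\begin{defn}
A nonempty set $Y\subseteq\bits^V$ is \emph{spread} if, for every $T\subseteq V\setminus\fix(Y)$ and every $a\in\bits^T$, a uniformly random $y\in Y$ satisfies
\[
 \Pr[y_T=a]\le2^{-(1-\eta)|T|}.
\]
\end{defn}

\begin{fact}\label{fact:spread}
Suppose that all members of $Z\subseteq\bits^V$ agree on $J$, and that $|Z|\ge2^{|V|-|J|-h}$.
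Then $Z$ has a spread subset $Y$ with $|\fix(Y)|\le|J|+h/\eta$.
\end{fact}
\begin{proof}
Choose a maximal $T\subseteq V\setminus J$ for which some $a\in\bits^T$ has $\Pr_{z\in Z}[z_T=a]\ge2^{-(1-\eta)|T|}$.
The empty set qualifies, so $T$ exists.
Let $Y=\{z\in Z:z_T=a\}$.
By maximality, each assignment to a nonempty $T'\subseteq V\setminus(J\cup T)$ has probability less than $2^{-(1-\eta)|T'|}$ in $Y$.
Thus $\fix(Y)=J\cup T$ and $Y$ is spread.
Finally,
\[
 2^{|V|-|J|-|T|}\ge|Y|\ge2^{|V|-|J|-h-(1-\eta)|T|},
\]
which gives $\eta|T|\le h$.
\end{proof}

Now fix a partition of the variables into \emph{blocks} $V_1,\dots,V_t$, and write $x^p$ for the restriction of $x$ to $V_p$.
A \emph{box} is a product $X=X_1\times\dots\times X_t$ with $X_p\subseteq\bits^{V_p}$.
If every factor is spread then so is the box, and $\fix(X)=\bigcup_p\fix(X_p)$.

The only property of the formula that we need is the following.
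It depends on the partition and on a parameter $0<\beta<1$, but not on the signs of the literals.

\begin{defn}
A set of variables $U$ \emph{threatens} a clause $C$ if, for some block $V_p$, more than $\beta k$ variables of $C$ lie in $U\cup V_p$.
A $k$-CNF is \emph{$(r,\theta)$-sparse} if every set $U$ with $|U|\le r$ threatens at most $\theta|U|$ of its clauses.
\end{defn}

A clause threatened by $U$ is threatened by every superset of $U$.
In a sparse formula, the empty set threatens no clause.

\section{Relating Proofs and Boxes}

In this section we show that every sparse formula is hard to refute.

\begin{thm}\label{thm:criterion}
Let $\beta,\eta\in(0,1)$, let $0<q\le1$ and $\lambda=\log(1/q)$, and let $w,R,\theta>0$ and $f\ge1$.
Let $F$ be a $k$-CNF on $n$ variables that is $(2R,\theta)$-sparse with respect to $\beta$ and the blocks $V_1,\dots,V_t$.
Suppose that
\begin{align}
 q|V_p|&\le w\quad\text{for all }p,\label{eq:1}\\
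 3tw/\eta&\le R/2,\label{eq:2}\\
 \theta(1+\lambda/\eta)&\le1/4,\label{eq:3}\\
 8fn\cdot2^{-(1-\eta)(1-\beta)k}&\le1.\label{eq:4}
\end{align}
Then every semantic refutation of $F$ of fan-in $f$ has length at least $2^w/(4t)$.
\end{thm}

We keep these hypotheses for the rest of the section.
The walk through the refutation will use boxes of the following kind.

\begin{defn}
A box $X$ is \emph{safe} if its factors are spread, $|\fix(X)|\le R$, and at least half of the points of $X$ satisfy all the clauses threatened by $\fix(X)$.
\end{defn}

The full cube is safe.
The first lemma concerns a single block.
After a few points are deleted, every remaining point has a spread set below it, even if we prescribe agreement on a set of coordinates.

\begin{lem}\label{lem:clean}
Let $V$ be a block, let $K\subseteq\bits^V$, and let $\varphi:\bits^V\to\mathbb R$.
There is a set $K'\subseteq K$ with $|K\setminus K'|\le2^{|V|-w}$ and the following property.
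For every $z\in K'$ and every $J\subseteq V$, there is a spread set $Y\subseteq K$ such that all $y\in Y$ have $y_J=z_J$ and $\varphi(y)\le\varphi(z)$, and
\begin{equation}\label{eq:fix}
 |\fix(Y)|\le 3w/\eta+(1+\lambda/\eta)|J| .
\end{equation}
\end{lem}
\begin{proof}
For $z\in K$ and $J\subseteq V$, let
\[
 Z(z,J)=\{y\in K: y_J=z_J,\ \varphi(y)\le\varphi(z)\}.
\]
Call $z$ \emph{$J$-low} if $|Z(z,J)|<2^{|V|-|J|-3w}q^{|J|}$.
Let $K'$ consist of the points of $K$ that are not $J$-low for any $J$.

Fix $J$ and an assignment to $J$.
If some $J$-low point extends this assignment, let $z^*$ be one with the largest value of $\varphi$.
All $J$-low points extending the assignment lie in $Z(z^*,J)$, so there are fewer than $2^{|V|-|J|-3w}q^{|J|}$ of them.
Summing over the assignments and over $J$, and using \eqref{eq:1}, we get
\[
 |K\setminus K'|\le2^{|V|-3w}(1+q)^{|V|}\le2^{|V|-3w}e^{w}\le2^{|V|-w}.
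\]
For $z\in K'$, apply Fact~\ref{fact:spread} to $Z(z,J)$ with $h=3w+\lambda|J|$.
\end{proof}

Let $L_1,\dots,L_\ell$ be a semantic refutation of $F$ of fan-in $f$, where $L_j$ is $a_j^Tx\ge b_j$.
Write $a_j^Tx=\sum_p\varphi_{j,p}(x^p)$, where $\varphi_{j,p}$ collects the terms in block $V_p$.
Set $K^0_p=\bits^{V_p}$.
For $j=1,\dots,\ell$, let $K^j_p$ be the subset of $K^{j-1}_p$ given by Lemma~\ref{lem:clean} for the function $\varphi_{j,p}$.
The boxes $K^j=\prod_pK^j_p$ satisfy $K^0\supseteq K^1\supseteq\dots\supseteq K^\ell$, and a uniformly random $x\in\bits^n$ has
\begin{equation}\label{eq:error}
 \Pr[x\notin K^\ell]\le\ell t2^{-w}.
\end{equation}

The next lemma passes from one safe box to another.

\begin{lem}\label{lem:transfer}
Let $X$ be a safe box, and let $A\subseteq[\ell]$ have size at most $f$.
At least a quarter of the points $x\in X$ have the following property.
For every $j\in A$ with $x\in K^j$, there is a safe box $Y\subseteq K^{j-1}$ such that $a_j^Ty\le a_j^Tx$ for all $y\in Y$.
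\end{lem}
\begin{proof}
Fix $j\in A$.
For every block $V_p$, every $z\in\bits^{V_p}$ and every $J\subseteq V_p$, we fix a set $Y_p(z,J)$.
If $z\in K^j_p$, it is a subset of $K^{j-1}_p$ as provided by Lemma~\ref{lem:clean}.
Otherwise it is the subcube $\{y:y_J=z_J\}$.
In both cases it is spread, its members agree with $z$ on $J$, and it satisfies \eqref{eq:fix}.

\medskip\noindent\textbf{Constructing the box.}
Given $x\in X$, we build a box $Y(x)=Y_1\times\dots\times Y_t$ in $t$ stages.
Initially $U_0=\fix(X)$ and no clause is \emph{secured}.
Stage $p$ does the following.
\begin{enumerate}
\item Start with $J_p=\emptyset$.
Consider each clause that is threatened by $U_{p-1}$ and is not yet secured.
If $x^p$ makes one of its literals true, put the variable of the first such literal into $J_p$ and declare the clause secured.
\item Set $Y_p=Y_p(x^p,J_p)$ and $U_p=U_{p-1}\cup\fix(Y_p)$.
\end{enumerate}
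The sets $J_p$, $Y_p$ and $U_p$ depend only on $x^1,\dots,x^p$.
Every point of $Y(x)$ satisfies every secured clause.
If $x\in K^j$, then $Y(x)\subseteq K^{j-1}$, and every $y\in Y(x)$ has $\varphi_{j,p}(y^p)\le\varphi_{j,p}(x^p)$ for all $p$, so that $a_j^Ty\le a_j^Tx$.
It remains to show that $Y(x)$ is safe for many $x$.

\medskip\noindent\textbf{Bounding the fixed variables.}
We show by induction on $p$ that
\[
 \sum_{s\le p}|\fix(Y_s)|\le R,\qquad\text{and hence}\qquad|U_p|\le2R.
\]
This holds for $p=0$ because $X$ is safe.
Suppose that $|U_{p-1}|\le2R$.
Every clause secured in the first $p$ stages is threatened by $U_{p-1}$ and contributes just one variable to $J_1\cup\dots\cup J_p$.
By sparsity, $\sum_{s\le p}|J_s|\le2\theta R$.
Now \eqref{eq:fix}, \eqref{eq:2} and \eqref{eq:3} give
\[
 \sum_{s\le p}|\fix(Y_s)|\le3tw/\eta+(1+\lambda/\eta)\cdot2\theta R\le R .
\]
In particular $|\fix(Y(x))|\le R$ for every $x$.
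Moreover, $U_t$ threatens at most $\theta|U_t|\le n$ clauses.

\medskip\noindent\textbf{Satisfying the threatened clauses.}
Choose $x$ uniformly from $X$, and then $y$ uniformly from $Y(x)$.
Let $N_p$ be the set of clauses threatened by $U_p$ but not by $U_{p-1}$.
Define a hybrid assignment to the variables outside $V_p$ by
\[
 h_p=(y^1,\dots,y^{p-1},x^{p+1},\dots,x^t).
\]
Let $B$ be the event that, for some $p$ and some $C\in N_p$, no literal of $C$ is made true by $h_p$.

Condition on $x^1,\dots,x^p$.
This determines $N_p$, $U_{p-1}$ and $Y_1,\dots,Y_{p-1}$.
Under this conditioning, $h_p$ is uniform on
\[
 Y_1\times\dots\times Y_{p-1}\times X_{p+1}\times\dots\times X_t .
\]
All these factors are spread, and their fixed coordinates lie in $U_{p-1}$.
A clause $C\in N_p$ is not threatened by $U_{p-1}$, so at least $(1-\beta)k$ of its variables lie outside $U_{p-1}\cup V_p$.
The conditional probability that $h_p$ falsifies all the corresponding literals is at most
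\[
 \xi=2^{-(1-\eta)(1-\beta)k}.
\]
Since $\sum_p|N_p|\le n$ always holds, we obtain $\Pr[B]\le\xi\sum_p\mathbb E|N_p|\le n\xi$.

Suppose that $x$ satisfies all clauses threatened by $U_0$ and that $B$ does not occur.
We claim that $y$ satisfies every clause $C$ threatened by $U_t$.
If $U_0$ threatens $C$, then some $x^s$ makes a literal of $C$ true, and $C$ is secured by the end of stage $s$.
Otherwise $C\in N_p$ for some $p$, and $h_p$ makes a literal of $C$ true in some block $V_s$ with $s\ne p$.
If $s<p$, this literal is true under $y$.
If $s>p$, it is true under $x^s$, and $C$ is threatened by $U_{s-1}\supseteq U_p$, so again $C$ is secured by the end of stage $s$.
This proves the claim.

Since $\fix(Y(x))\subseteq U_t$, the box $Y(x)$ is therefore safe whenever $x$ satisfies the clauses threatened by $U_0$ and $\Pr[B\mid x]\le1/2$.

\medskip\noindent\textbf{Treating all premises.}
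The first of these two conditions does not depend on $j$, and it holds for at least half of $X$.
By Markov's inequality, the second fails for at most a $2n\xi$ fraction of $X$ for each $j\in A$.
By \eqref{eq:4} we have $2fn\xi\le1/4$.
So at least a quarter of $X$ meets both conditions for all $j\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $\ell<2^w/(4t)$.
Call $j\in[\ell]$ \emph{reachable} if there is a safe box inside $K^{j-1}$ all of whose points violate $L_j$.

Apply Lemma~\ref{lem:transfer} to the full cube with $A=\{\ell\}$.
By \eqref{eq:error}, less than a quarter of the cube lies outside $K^\ell$, so we obtain a safe box inside $K^{\ell-1}$.
Every Boolean point violates $L_\ell$, so $\ell$ is reachable.

Let $j$ be the least reachable index, witnessed by the box $X$.
Suppose first that $L_j$ represents a clause $C$.
Every point of $X$ falsifies $C$, so all variables of $C$ lie in $\fix(X)$.
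Then $\fix(X)$ threatens $C$, which contradicts the safety of $X$.

Otherwise let $A\subseteq[j-1]$ index the premises of $L_j$, and take a point $x\in X$ with the property in Lemma~\ref{lem:transfer}.
Since $x$ violates $L_j$, it violates $L_i$ for some $i\in A$.
Also $x\in K^{j-1}\subseteq K^i$.
Hence there is a safe box $Y\subseteq K^{i-1}$ such that $a_i^Ty\le a_i^Tx<b_i$ for all $y\in Y$.
Thus $i<j$ is reachable, a contradiction.
\end{proof}

\section{Lower Bounds for Random CNFs}

We now apply Theorem~\ref{thm:criterion} to random formulas, and then examine how far the resulting bounds could be improved.

\subsection{The Trade-off Between Length and Density}

\begin{thm}\label{thm:main}
Let $0<\gamma<1$ and $\varepsilon>0$, and put $\sigma=2/(1-\gamma)+\varepsilon$.
There are constants $c,\delta>0$ such that the following holds for all $m\ge1$ and $c\log n\le k\le n$.
With probability $1-O(1/n)$ over $F\sim\cF(m,n,k)$, every semantic refutation of $F$ of fan-in $2^{\gamma k}$ has length at least
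\[
 2^{\delta n/m^{\sigma/k}} .
\]
\end{thm}

\begin{cor}\label{cor:LS}
For all constants $D\ge1$ and $\varepsilon>0$ there is a constant $c$ such that the following holds for $c\log n\le k\le n$.
With high probability, every refutation of $F\sim\cF(m,n,k)$ by Cutting Planes steps and degree-$D$ steps has length $2^{\Omega(n/m^{(2+\varepsilon)/k})}$.
This includes dag-like Cutting Planes, $\LS$ and $\LS_+$.
The bound is $2^{\Omega(n)}$ if $m=2^{O(k)}$, and it is $2^{\Omega(n^{1-2\alpha-\varepsilon})}$ if $m\le n^{\alpha k}$ with $\alpha<1/2$.
\end{cor}
\begin{proof}
Choose $\gamma>0$ with $2/(1-\gamma)\le2+\varepsilon/2$, and apply Theorem~\ref{thm:main} with $\varepsilon/2$ in place of $\varepsilon$.
Increase $c$ so that $2^{\gamma k}\ge D(n+1)^D$, and use Proposition~\ref{prop:fanin}.
\end{proof}

To prove the theorem we need to know that random formulas are sparse.

\begin{lem}\label{lem:sparse}
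Let $0<\kappa<\beta<1$ and $0<\rho\le1/16$.
Suppose that $\rho n\ge2$, that $\kappa k\ge\log n$, and that $m\rho^{(\beta-\kappa)k}\le16^{-k}$.
Fix a partition of the variables into $t=\lceil1/\rho\rceil$ blocks, each of size at most $2\rho n$.
With probability at least $1-(n+1)/n^2$, a formula $F\sim\cF(m,n,k)$ is $(2\rho n,\theta)$-sparse, where
\[
 \theta=\frac{2\log n}{\kappa k\log(1/\rho)} .
\]
\end{lem}
\begin{proof}
Fix a set $U$ of size $s\le2\rho n$.
Each set $U\cup V_p$ has at most $4\rho n$ elements.
List the variables of a random clause in random order.
Any $b$ specified positions all fall in $U\cup V_p$ with probability at most $(4\rho)^b$.
Since $t\le n\le2^k$, the probability $\pi$ that $U$ threatens a random clause satisfies
\[
 \pi\le t\,2^k(4\rho)^{\beta k}\le16^k\rho^{\beta k}.
\]
Hence $m\pi\le\rho^{\kappa k}$.

Let $u=\lfloor\theta s\rfloor+1$.
By the choice of $\theta$, we have $n^s=\rho^{-\kappa k\theta s/2}\le\rho^{-\kappa ku/2}$.
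The clauses are independent, so the probability that some set of size $s$ threatens at least $u$ clauses is at most
\[
 n^s\rho^{\kappa ku}\le\rho^{\kappa ku/2}\le2^{-2\kappa k}\le n^{-2}.
\]
Summing over the at most $n+1$ values of $s$, including $s=0$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose constants $0<\kappa<\beta<1-\gamma$ such that $\sigma(\beta-\kappa)\ge2+\kappa$.
This is possible with $\beta$ close to $1-\gamma$ and $\kappa$ small.
Next choose $0<\eta<1$ so small that
\[
 \zeta:=(1-\eta)(1-\beta)-\gamma>0 .
\]
Define the constants
\[
 c_1=\frac{\eta}{12\cdot16^{\sigma}},\qquad
 c_2=\sup_{0<x\le1}x^\kappa\log(8/x),\qquad
 \delta=\frac{c_1}{1+c_2}.
\]

Write $M=n/m^{\sigma/k}$.
Every refutation has at least two lines, so we may assume that $\delta M>1$.
Put
\[
 \rho=(16\,m^{1/k})^{-1/(\beta-\kappa)} .
\]
Then $\rho\le1/16$ and $m\rho^{(\beta-\kappa)k}=16^{-k}$.
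Also
\begin{equation}\label{eq:M}
 M=16^\sigma\rho^{\sigma(\beta-\kappa)}n\le16^\sigma\rho^{2+\kappa}n .
\end{equation}
As $M>1/\delta\ge16^\sigma$, this gives $\rho^2n\ge1$, and so $\rho n\ge2$.

Divide the variables into $t=\lceil1/\rho\rceil\le2/\rho$ blocks of size at most $\lceil\rho n\rceil\le2\rho n$.
If $c\ge1/\kappa$, then Lemma~\ref{lem:sparse} shows that with probability $1-O(1/n)$ the formula is $(2\rho n,\theta)$-sparse with
\[
 \theta=\frac{2}{\kappa c\log(1/\rho)} .
\]
We apply Theorem~\ref{thm:criterion} with
\[
 R=\rho n,\qquad w=\frac{\eta\rho^2n}{12},\qquad q=\frac{\eta\rho}{24},\qquad f=2^{\gamma k}.
\]
Conditions \eqref{eq:1} and \eqref{eq:2} follow from $|V_p|\le2\rho n$ and $t\le2/\rho$.
For \eqref{eq:3}, note that $\lambda=\log(1/\rho)+\log(24/\eta)$ and $\log(1/\rho)\ge1$.
Therefore
\[
 \theta\Big(1+\frac\lambda\eta\Big)\le\frac{2}{\kappa c}\Big(1+\frac{1+\log(24/\eta)}{\eta}\Big),
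\]
which is at most $1/4$ for a large enough constant $c$.
The left side of \eqref{eq:4} equals $8n2^{-\zeta k}\le8n^{1-\zeta c}$, which is at most $1$ when $c\ge4/\zeta$ and $n\ge2$.

Thus every refutation of fan-in $f$ has length $\ell\ge2^w/(4t)\ge2^w\rho/8$.
By \eqref{eq:M} we have $w\ge c_1M\rho^{-\kappa}$.
Since $\delta M>1$, we also have $\log(8/\rho)\le c_2\rho^{-\kappa}\le c_2\delta M\rho^{-\kappa}$.
It follows that
\[
 \log\ell\ge(c_1-c_2\delta)M\rho^{-\kappa}=\delta M\rho^{-\kappa}\ge\delta M. \qedhere
\]
\end{proof}

Sparsity depends only on which variables occur in each clause.
Theorem~\ref{thm:main} therefore remains true if the signs of the literals are chosen adversarially after the variables have been drawn.

\subsection{Upper Bounds}

We finish with the elementary upper bounds quoted in the introduction.

\begin{prop}\label{prop:limits}
Let $\log n\le k\le n$ and $m\ge n2^k$.
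With high probability, $F\sim\cF(m,n,k)$ has the following properties.
\begin{enumerate}
\item Its first $n2^k$ clauses are unsatisfiable.
Hence it has a semantic refutation of fan-in $n2^k$ with a single inference.
\item It has a Cutting Planes refutation of length $2^{O(k+n/m^{1/k})}$.
\item If $k\le n/4$ and $m\ge2n8^k$, then for every set $S$ of at least $n/2$ variables, the clauses lying inside $S$ are unsatisfiable.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a set $S$ of $s\ge k$ variables and an assignment to it.
A random clause lies inside $S$ and is falsified by this assignment with probability
\[
 \pi_s=2^{-k}\binom sk\Big/\binom nk\ge\Big(\frac{s-k}{2n}\Big)^k .
\]
So among $m'$ random clauses, those inside $S$ are satisfiable with probability at most $2^se^{-m'\pi_s}$.

For the first item, take $s=n$ and $m'=n2^k$.
Since $\pi_n=2^{-k}$, the probability is at most $(2/e)^n$.

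For the second, take $s=\min\{n,\ k+\lceil4n/m^{1/k}\rceil\}$.
If $s<n$ then $m\pi_s\ge2^k\ge n$, and if $s=n$ then $m\pi_s\ge n$ as well.
Thus the clauses on the first $s$ variables are unsatisfiable with high probability.
Branching on these variables gives a Resolution refutation with at most $2^{s+1}$ clauses.
Cutting Planes simulates each step with $O(n)\le O(2^k)$ lines.

For the third, $s\ge n/2$ gives $\pi_s\ge8^{-k}$.
A union bound over $S$ bounds the failure probability by $4^ne^{-2n}=o(1)$.
\end{proof}

The first item shows that Theorem~\ref{thm:main} fails for every $\gamma>1$ once $k$ is a large enough multiple of $\log n$.
The second shows that the exponent $\sigma$ cannot be lowered below $1$.
By the third, when $m\ge2n8^k$, every division of the variables between two players gives one of them an unsatisfiable subformula.
Conjoining its clauses one at a time yields a refutation with $O(m)$ Boolean lines, each of which that player can evaluate alone.
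So the lower bounds of \cite{FPPR} for proofs whose lines have low two-party communication complexity cannot extend to these densities.

\end{document}
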